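\documentclass[twocolumn,amsmath,amssymb]{revtex4}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ODD}{\mathbf{O}(D,D)}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\rd}{{\rm d}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\hcL}{\hat{\cal L}}
\newcommand{\brP}{\bar{P}}
\newcommand{\brV}{\bar{V}}
\newcommand{\bre}{\bar{e}}
\newcommand{\brn}{{\bar{n}}}
\newcommand{\brk}{{\bar{k}}}
\newcommand{\bru}{\bar{u}}
\newcommand{\ep}{\epsilon}
\newcommand{\brep}{\bar{\epsilon}}

\begin{document}

\title{Stringy differential geometry, beyond two derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-derivative action of the closed string massless sector is a single $\ODD$ scalar curvature. Here we show that manifest, background independent $\ODD$ symmetry extends to the whole tree-level effective action, at every order in $\alpha'$. We assume the standard dimension independent covariant action and the left-right factorization of its amplitudes. For type II strings the generalized metric and the dilaton suffice, while for bosonic and heterotic strings we use the double-vielbein. Further, we prove that the undeformed geometry has no curvature beyond the two known ones: every dimension independent covariant tensor containing derivatives vanishes on shell. The gauge symmetry must therefore receive corrections, and we show that these are $\ODD$ covariant as well.
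\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Whether a symmetry is visible in a Lagrangian depends on the field variables. In electrodynamics, for instance, the four-potential displays the Lorentz group which the electric and magnetic fields conceal. Given a symmetry of a theory, we may always ask if some local choice of fields displays it.

For closed strings this question concerns T-duality. The tree-level effective action of the metric, the two-form and the dilaton reads
\be
\begin{split}
I=\int\!\rd^{D}x\sqrt{-g}\,e^{-2\phi}\Big(&R+4(\partial\phi)^{2}-\tfrac{1}{12}H^{2}\\
&+\textstyle\sum_{k\geq1}\alpha'^{k}L_{k}\Big)\,,
\end{split}
\label{action}
\ee
where $L_{k}$ has $2k+2$ derivatives. Its toroidal reductions have a continuous duality symmetry at all orders in $\alpha'$~\cite{Sen}. Double field theory~\cite{Siegel,DFT} exhibits this symmetry before any reduction, through the variables
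\be
e^{-2d}=\sqrt{-g}e^{-2\phi},~~
\cH_{AB}=\begin{pmatrix}g^{-1}&-g^{-1}B\\ Bg^{-1}&g-Bg^{-1}B\end{pmatrix}.
\ee
Capital indices are contracted with the off-diagonal $\ODD$ metric $\cJ_{AB}$. We solve the level matching constraint by $\partial_{A}=(0,\partial_{\mu})$, and write `$\equiv$' for an equality which uses it. Diffeomorphisms and one-form gauge transformations form the double-gauge symmetry, $\delta_{X}=\hcL_{X}$, with
\be
\begin{split}
\hcL_{X}T_{A}&=X^{B}\partial_{B}T_{A}+(\partial_{A}X_{B}-\partial_{B}X_{A})T^{B}\,,\\
\hcL_{X}e^{-2d}&=\partial_{A}(X^{A}e^{-2d})\,.
\end{split}
\label{Lie}
\ee
From the projections $P=\frac12(\cJ+\cH)$ and $\brP=\cJ-P$, Jeon, Lee and Park~\cite{JLP} built a semi-covariant derivative and two covariant curvatures,
\be
P_{I}{}^{A}\brP_{J}{}^{B}S_{AB}\,,\qquad\cH^{AB}S_{AB}\,.
\label{curv}
\ee
The scalar is the two-derivative Lagrangian, and the vanishing of both gives its field equations. They also suggested that this geometry might organize the $L_{k}$.

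That problem has since been studied order by order. Hohm and Zwiebach found no covariant Riemann tensor determined by $\cH$ and $d$, and no $\ODD$ form of its square~\cite{HZRiem}. At order $\alpha'$ the bosonic and heterotic strings have no background independent formulation in terms of $\cH$ and $d$~\cite{HohmBI}, but Marqu\'es and N\'u\~nez gave one with a vielbein~\cite{MN}. Their correction generates an infinite tower~\cite{gBdR}, recently followed up to eight derivatives~\cite{Bootstrap}, which misses the $\zeta(3)\alpha'^{3}$ term. Obstructions to this term were reported in \cite{HW,HKW}. Very recently, however, Hohm, Marqu\'es and Pereyra-Grau obtained it explicitly in terms of $\cH$ and $d$, with corrected gauge transformations, by a computer calculation at first order in its coefficient~\cite{HMP}. This is the result closest to ours. To our knowledge, the complete $\alpha'$ series has been treated only for purely time dependent fields~\cite{HZcosmo}, or as an expansion about a fixed background, which closed string field theory provides in principle~\cite{HZalpha}.

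In this work we treat all orders at once. We start from two assumptions.
\begin{itemize}
\item[(a)] Each $L_{k}$ is a contraction of the Riemann tensor, $H$, $\nabla\phi$ and their covariant derivatives, given by one formula for all $D$. Moreover $L_{1}=0$, and the other $L_{k}$ are at least cubic in the fluctuations about flat space.
\item[(b)] For transverse polarizations $\ep_{i}\otimes\brep_{i}$, the tree amplitudes of (\ref{action}) contain no product $\ep_{i}\cdot\brep_{j}$, for any $D$.
\end{itemize}
For the NS-NS sector of type II strings, (a) is the standard form of the effective action~\cite{EA}, and (b) holds because it generates the Kawai--Lewellen--Tye amplitudes~\cite{KLT}, read as dimension independent functions of scalar products. We do not rederive these facts about string theory.

By an \emph{$\ODD$ expression} we mean a finite linear combination, with $D$-independent coefficients, of contractions of $\cJ$, $\cH$ and derivatives of $\cH$ and $d$. Our results are the following.
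{\it
\begin{itemize}
\item[(I)] Given (a) and (b), a local field redefinition, as a formal series in $\alpha'$, turns (\ref{action}) into
\be
I\equiv\int e^{-2d}\Big(\cH^{AB}S_{AB}+\sum_{k\geq2}\alpha'^{k}\cL_{k}\Big)\,,
\label{main}
\ee
where every $\cL_{k}$ is an $\ODD$ expression. This action is invariant under a deformation of (\ref{Lie}) whose terms are all $\ODD$ expressions.
\item[(II)] The analogous statement holds for the bosonic and heterotic strings, with the double-vielbein in place of $\cH$.
\item[(III)] Let $T$ be an $\ODD$ expression of rank $r$ with $N\geq1$ derivatives. If $\delta_{X}T\equiv\hcL_{X}T$ under the undeformed transformations, in all dimensions or just in one with $2D>2N+r$, then $T$ is a sum of terms each containing one of the curvatures (\ref{curv}) or a partial derivative of it.
\end{itemize}}
\noindent Statement (III) needs neither (a) nor (b).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
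\section{Chiral expansion}
We expand about $g=\eta$, $B=0$, $d=0$, where the double-vielbein of \cite{JLP} is
\be
V^{A}{}_{m}=\tfrac{1}{\sqrt2}(\eta_{\mu m},\delta^{\nu}_{m})\,,\quad
\brV^{A}{}_{\brn}=\tfrac{1}{\sqrt2}(-\eta_{\mu\brn},\delta^{\nu}_{\brn})\,.
\ee
As fluctuations we take $d$ and
\be
h_{m\brn}=V^{A}{}_{m}\brV^{B}{}_{\brn}\cH_{AB}=(\delta g-\delta B)_{m\brn}+\cdots\,.
\ee
The other two blocks of $\cH$ are then $(1+hh^{t})^{1/2}$ and $(1+h^{t}h)^{1/2}$. We call unbarred indices left and barred ones right. The index of a derivative may serve as either. A contraction of a left with a right index, neither of them on a derivative, is \emph{mixed}, and a polynomial without mixed contractions is \emph{chiral}. Every $\ODD$ expression has a chiral expansion, as observed by Hohm~\cite{HohmKLT} (see also \cite{Twofold}). Statement (I) is a converse of this observation.

We also need a wider class. An \emph{affine expression} is a polynomial in the derivatives of $g$, $B$, $d$, contracted with $g$ and its inverse. The $L_{k}$ and the $\ODD$ scalars are examples. For an expression of either class, its \emph{degree} is the lowest order in the fluctuations at which it does not vanish, and its \emph{leading term} is the term of that order. Constant $\GL(D)$ transformations and shifts of $B$ bring $g$ and $B$ to their background values at any chosen point. Hence a leading term is \emph{differentiated}, by which we mean that each field in it carries a derivative. In particular the degree of a nonzero expression cannot exceed its number of derivatives.

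Conversely, any differentiated polynomial is the leading term of an affine expression, its \emph{lift}: replace $h$ by $g-B$ and $\eta$ by $g$. If the polynomial is chiral, the lift can be chosen to be an $\ODD$ expression. For this we write $\partial\cdots\partial h$ as $V^{t}(\partial\cdots\partial\cH)\brV$ and $\partial$ as $\sqrt2V^{t}\partial$ or $\sqrt2\brV^{t}\partial$, with field dependent vielbeins. These pair up into $VV^{t}=P$ and $\brV\brV^{t}=-\brP$.

A polynomial of order $m$ is determined by its multilinear value on $m$ waves $e^{p_{i}\cdot x}$. We refer to the $m$ fields as \emph{legs} and to their indices as \emph{slots}. The value is a polynomial in the scalar products of complex momenta and polarizations. As $D$ is arbitrary, these products are independent variables.

Up to constant factors, the curvatures (\ref{curv}) linearize to
\be
\begin{split}
E_{m\brn}&=\Box h_{m\brn}-\partial_{m}\bru_{\brn}-\partial_{\brn}u_{m}+4\partial_{m}\partial_{\brn}d\,,\\
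E_{0}&=\partial\cdot u=\partial\cdot\bru\,,
\end{split}
\label{E}
\ee
where
\be
u_{m}=\partial^{\brk}h_{m\brk}+4\partial_{m}d\,,\quad
\bru_{\brn}=\partial^{k}h_{k\brn}+4\partial_{\brn}d\,.
\label{u}
\ee
With $\ep\cdot p=\brep\cdot p=0$, we introduce four types of solutions of $E=0$, which we call \emph{test waves}:
\be
\begin{array}{c|ccccl}
\text{type}&h&d&u&\bru&\\ \hline
h&\ep\otimes\brep&0&0&0&(p^{2}=0)\\
u&\ep\otimes p&0&p^{2}\ep&0&\\
\bru&p\otimes\brep&0&0&p^{2}\brep&\\
d&p\otimes p&-p^{2}/4&0&0&
\end{array}
\label{waves}
\ee
The last three are pure gauge. By (\ref{E}), they span all the solutions with $p^{2}\neq0$.

Equations (\ref{E}) and (\ref{u}) let us eliminate $\Box h$ and the divergences of $h$, $u$, $\bru$, one leg after another. Thus any polynomial has a \emph{normal form},
\be
t=\textstyle\sum_{\tau}t_{\tau}+K\cdot E\,.
\label{normal}
\ee
Here $K\cdot E$ denotes a sum of products of polynomials $K$ with derivatives of $E_{m\brn}$ or $E_{0}$, and $\tau$ assigns one of the fields $h,u,\bru,d$ to each leg. In $t_{\tau}$ no slot is contracted with the momentum of its own leg, and no $h$ leg carries $\Box$. The reduction preserves chirality. It also preserves the number of derivatives on each leg, if $u$ and $\bru$ count as one.

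By (\ref{waves}), a leg $u$, $\bru$ or $d$ is nonzero only on the wave of its own type. Therefore, if $\tau$ has the fewest legs other than $h$ among the terms present,
\be
t\,\big|_{\text{waves of types }\tau}\;\propto\;t_{\tau}\prod_{i\text{ not of type }h}p_{i}^{2}\,,
\label{triangle}
\ee
with a nonzero constant of proportionality. If $t$ vanishes on all test waves, every $t_{\tau}$ must then vanish, so that
\be
t=0\text{ on all test waves}\quad\Longrightarrow\quad t=K\cdot E\,.
\label{ideal}
\ee
If $t$ is chiral and differentiated, so is $K$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Total derivatives}
For an action we must also allow momentum conservation. Partial integration can strip a field of its derivatives, after which the result has no lift. The key step is to show that this can be avoided.

{\it Let $t$ be a scalar polynomial with $m\geq3$ legs and $N$ derivatives, whose values on test waves with $\sum p_{i}=0$ contain no mixed product. Then
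\be
t=t_{\rm chiral}+K\cdot E+\partial_{\mu}J^{\mu}+t_{\rm alt}\,,
\label{decomp}
\ee
where we may take $t_{\rm alt}=0$. If $t$ is differentiated and $N\geq5$, we may instead require $t_{\rm chiral}$, $K$ and $J$ to be differentiated. In that case $t_{\rm alt}$ occurs only for $m=N$. It has one derivative on each leg and is antisymmetric in the derivative indices.}

To prove this, pass to the normal form and choose $\tau$ as in (\ref{triangle}). Move the chiral monomials of $t_{\tau}$ to $t_{\rm chiral}$, and call the remainder $f$. For $m\geq3$, momentum conservation does not force the factors $p_{i}^{2}$ in (\ref{triangle}) to vanish, and it does not constrain the mixed products. Hence, when $\sum p_{i}=0$, $f$ is independent of the mixed products. Since each of its monomials contains one, $f$ vanishes there.

Now $f$ is a polynomial in
\be
s_{ij}=p_{i}\cdot p_{j}\,,\quad a_{\sigma j}=\ep_{\sigma}\cdot p_{j}\,,\quad b_{\sigma\sigma'}=\ep_{\sigma}\cdot\ep_{\sigma'}\,,
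\ee
where $\sigma$ runs over all slots. We omit $s_{ii}$ for an $h$ leg, and $a_{\sigma j}$ when $\sigma$ belongs to the leg $j$. As is customary for conservation laws~\cite{BBH}, we form a Koszul complex $\cK$. We adjoin anticommuting variables $\theta_{i}$, $\psi_{\sigma}$, graded by their number, and define a differential by
\be
Q\theta_{i}=\textstyle\sum_{j}s_{ij}\,,\qquad Q\psi_{\sigma}=\sum_{j}a_{\sigma j}\,.
\label{Q}
\ee
An element linear in $\theta,\psi$ is a current, with $\theta_{i}$ and $\psi_{\sigma}$ standing for $p_{i}^{\mu}$ and $\ep_{\sigma}^{\mu}$, and $Q$ is its divergence. We keep only the elements multilinear in the slots. We give weight two to $s,\theta$, weight one to $a,\psi$, and add one for each $u$ or $\bru$ leg. Then $Q$ preserves the weight, and $f$ has weight $N$.

Momentum conservation is the vanishing of the linear forms (\ref{Q}). Thus $f=QJ$ for some $J$. The difference $f-\partial_{\mu}J^{\mu}$ consists of terms containing an omitted variable, so its normal form has strictly more legs other than $h$. Iteration therefore terminates and yields (\ref{decomp}).

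It remains to show that $J$ can be chosen differentiated. Let $W$ be the set of $h$ and $d$ legs. For disjoint $S,S'\subset W$, define $\cK_{S}^{S'}$ by setting $p_{j}=\theta_{j}=0$ for $j\in S$, and by keeping only the monomials which involve $p_{j}$ or $\theta_{j}$ for every $j\in S'$. We know that $f\in\cK^{W}_{\emptyset}$ is exact in $\cK$, and we want it to be exact in $\cK^{W}_{\emptyset}$. Setting one more momentum to zero gives a short exact sequence,
\be
0\to\cK_{S}^{S'\cup j}\to\cK_{S}^{S'}\to\cK_{S\cup j}^{S'}\to0\,,
\ee
and hence the exact sequence of homology groups,
\be
H_{l+1}(\cK_{S\cup j}^{S'})\to H_{l}(\cK_{S}^{S'\cup j})\to H_{l}(\cK_{S}^{S'})\,.
\label{LES}
\ee

We first compute $H_{|S|}(\cK_{S}^{\emptyset})$ for nonempty $S$. The homology of a Koszul complex of linear forms is the quotient ring by these forms, times the exterior algebra on the linear relations among them. Let $n=m-|S|$ legs keep their momenta. The forms $Q\psi_{\sigma}$ involve disjoint sets of variables, and are nonzero for $n\geq2$. There are four cases.
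\begin{itemize}
\item $n\geq3$. A relation $\sum c_{i}Q\theta_{i}=0$ requires $c_{i}+c_{j}=0$ for all $i\neq j$. So there is none, and $H_{|S|}=0$.
\item $n=2$. There is one relation if both legs are of type $h$, namely $\theta_{1}-\theta_{2}$, and none otherwise. It matters only for $|S|=1$. The only variables of positive weight left in the quotient are one $a_{\sigma j}$ for each slot of the leg in $S$. The weight is at most $2+2=4$.
\item $n=1$. No variable of positive weight is left in the quotient. The relations are among the $\theta$ and the $\psi$'s of the remaining leg, so the weight is again at most $4$.
\item $n=0$. Here $Q=0$, and $H_{m}$ consists of products of $m$ of the $\psi$'s, with coefficients depending on $b$. Its weight is $m$.
\end{itemize}
In weight $N\geq5$, induction on $|S'|$ with (\ref{LES}) now gives
\be
H_{|S|}(\cK_{S}^{S'})=0\qquad\text{for }S\neq\emptyset\,,
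\label{vanish}
\ee
unless $m=N$ and $S\cup S'$ contains all the legs. Outside this exception, (\ref{LES}) with $S=\emptyset$ and $l=0$ shows that each map $H_{0}(\cK^{S'\cup j}_{\emptyset})\to H_{0}(\cK^{S'}_{\emptyset})$ is injective. Thus $f$ is exact in $\cK^{W}_{\emptyset}$, as desired.

In the exceptional case, the same argument makes $f$ exact in $\cK_{\emptyset}^{\{2,\dots,m\}}$. Its class then lies in the image of the first of the connecting maps
\be
H_{j}\big(\cK_{\{1,\dots,j\}}^{\{j+1,\dots,m\}}\big)\to H_{j-1}\big(\cK_{\{1,\dots,j-1\}}^{\{j,\dots,m\}}\big)\,.
\ee
For $j\geq2$ these maps are onto, by (\ref{LES}) and (\ref{vanish}). On elements without $\theta$, the $j$-th map acts as $\sum_{\sigma}a_{\sigma j}\partial/\partial\psi_{\sigma}$. Their composition sends $\psi_{\sigma_{1}}\cdots\psi_{\sigma_{m}}$ to $\pm\det(a_{\sigma_{i}j})$. Up to $Q\cK^{W}_{\emptyset}$, $f$ is therefore a combination of such determinants. With the omitted variables restored, they form $t_{\rm alt}$. Since $t_{\rm alt}$ is itself a total derivative, subtracting it does not disturb the iteration. This completes the proof.

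%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Effective action}
We call an action \emph{admissible} if it arises from (\ref{action}) by shifting the fields by affine expressions, of degree at least two and of positive order in $\alpha'$. Such an action has the quadratic term of the two-derivative theory, and a gauge symmetry with the usual linearization.

We compute its amplitudes by the perturbiner method~\cite{Perturbiner}. Take $m$ test waves, multiply them by commuting parameters with $\nu_{i}^{2}=0$, and write the fields $\Phi=(h,d)$ as
\be
\Phi=\sum_{\emptyset\neq U\subset\{1,\dots,m\}}\nu_{U}\Phi_{U}\,e^{p_{U}\cdot x}\,,
\label{multi}
\ee
with $\nu_{U}=\prod_{i\in U}\nu_{i}$ and $p_{U}=\sum_{i\in U}p_{i}$. At order $\nu_{U}$ the field equations read $E(\Phi_{U})=F$. The source $F$ is built from the proper subsets of $U$, using vertices with at most $|U|+1$ legs. Once the lower equations hold, the Noether identity gives, for $p=p_{U}$,
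\be
p^{m}F_{m\brn}=-p_{\brn}F_{0}\,,\qquad p^{\brn}F_{m\brn}=-p_{m}F_{0}\,.
\ee
For $p^{2}\neq0$ a solution is then
\be
h_{m\brn}=F_{m\brn}/p^{2}\,,\qquad d=F_{0}/(2p^{2})\,,
\label{solve}
\ee
and it is unique up to a gauge transformation. Chiral vertices give a chiral $\Phi_{U}$.

For $m\geq3$ and $\sum p_{i}=0$, we can generically solve for all $|U|\leq m-2$. Let $\cA$ be the coefficient of $\nu_{1}\cdots\nu_{m}$ in the Lagrangian density. The $\Phi_{U}$ with $|U|\geq m-1$ drop out of it, since they multiply the equations with $|U|\leq1$. Total derivatives drop out too. Hence $\cA$ is gauge invariant, and it is the same for all admissible actions. It vanishes if one wave is pure gauge, for then $\nu_{i}$ can be gauged away from the solution. Otherwise it is the usual tree amplitude. By (b), $\cA$ never contains a mixed product.

We now prove (I) by induction. Suppose an admissible action has the form
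\be
I=I_{\mathbf O}+\alpha'^{k}\int e^{-2d}L'+O(\alpha'^{k+1})\,.
\label{induct}
\ee
Here $I_{\mathbf O}$ is of the form (\ref{main}), and $L'$ is affine, with $N=2k+2\geq6$ derivatives, degree $m\geq3$ and leading term $t$. We also suppose that the higher orders have degree at least three. By (a), this is true at the start.

Up to order $\alpha'^{k}$, the equations with $|U|\leq m-2$ involve only $I_{\mathbf O}$. Thus
\be
\cA=(\text{chiral})+\alpha'^{k}\,t+O(\alpha'^{k+1})\,,
\ee
and $t$ has the decomposition (\ref{decomp}), with all terms differentiated. We treat them in turn.
\begin{itemize}
\item We lift $t_{\rm chiral}$ to an $\ODD$ expression and add it to $I_{\mathbf O}$.
\item We lift $J^{\mu}$ and discard $\partial_{\mu}(e^{-2d}J^{\mu})$.
\item In $K\cdot E$ we move the derivatives from $E$ to $K$, which only adds a differentiated current. The variation of the two-derivative action is linear in the curvatures (\ref{curv}). So we cancel this term by shifting the fields by $\alpha'^{k}$ times a suitable multiple of the lift of $K$.
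\end{itemize}
The shift has degree $m-1\geq2$, so the action stays admissible. Its further effects are affine, of higher order in $\alpha'$, and of degree at least three. For $m<N$ we thus regain (\ref{induct}) with a larger degree.

At $m=N$ the same steps leave only the lift of $t_{\rm alt}$,
\be
L'=Y^{[\mu_{1}\cdots\mu_{N}]}_{I_{1}\cdots I_{N}}(g)\,\partial_{\mu_{1}}\varphi^{I_{1}}\cdots\partial_{\mu_{N}}\varphi^{I_{N}}\,,
\label{top}
\ee
with $\varphi^{I}=(g,B,d)$. By antisymmetry a term contains at most one $\partial d$. We remove it by writing $e^{-2d}\partial d=-\frac12\partial e^{-2d}$ and integrating by parts, which preserves the form (\ref{top}). So let $L'$ be free of $d$, and denote its leading term by $\Omega$.

As $\Omega$ is a total derivative, it contributes neither to the field equations nor to $\cA$. The argument above therefore applies to the term $t'$ of order $N+1$ in $e^{-2d}L'$. Although $t'$ is not differentiated, the first form of (\ref{decomp}) holds:
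\be
t'=t_{\rm chiral}+K\cdot E+\partial_{\mu}J^{\mu}\,.
\label{tprime}
\ee
Take the leg $0$ to be $d$ and the legs $1,\dots,N$ to be $h$, so that $t'=-2\Omega$. Substitute $p_{0}=-\sum_{i\geq1}p_{i}$, and extract the part which is multilinear and totally antisymmetric in $p_{1},\dots,p_{N}$. This leaves $\Omega$ unchanged, preserves chirality and kills $\partial_{\mu}J^{\mu}$. It also kills $K\cdot E$, each term of which has a symmetric factor $p_{i}^{\mu}p_{i}^{\nu}$ for some $i\geq0$. Hence $\Omega$ is chiral. Its $\ODD$ lift differs from $L'$ by an expression of degree greater than $N$, that is, by zero. The order $\alpha'^{k}$ is now complete, and induction on $k$ gives (\ref{main}).

Next we turn to the gauge symmetry. Let $\delta_{X}=\hcL_{X}+\cdots$ be any transformation made of $\ODD$ expressions. Partial integration gives
\be
\delta_{X}I\equiv\int e^{-2d}X^{A}\cN_{A}\,,
\ee
where $\cN_{A}$ is a series of $\ODD$ expressions, linear in the field equations of $I$. Suppose it starts at order $\alpha'^{k}$, where it has degree $m$. It vanishes on the solution (\ref{multi}) with $m$ independent momenta, so its leading term vanishes on all test waves. By (\ref{ideal}) this term is $K\cdot E$, with $K$ chiral and differentiated.

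We lift $K$, and lift $E$ to the curvatures (\ref{curv}). After partial integration, the resulting part of $\delta_{X}I$ equals the variation of the two-derivative action under some $\ODD$ covariant shift of $\cH$ and $d$. Subtracting this shift from $\delta_{X}$ raises the degree of $\cN_{A}$ at order $\alpha'^{k}$. After finitely many steps this order vanishes. Starting from $\delta_{X}=\hcL_{X}$, we obtain a symmetry to all orders, which finishes the proof of (I).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Double-vielbein}
The bosonic and heterotic strings have $L_{1}\neq0$, and (\ref{decomp}) does not control $N=4$. For this one order we rely on \cite{MN}. We set the heterotic gauge fields to zero.

Introduce two vielbeins $e$, $\bre$ for the same metric, and let
\be
\hat H=\rd B+\alpha'\big[c\,\Omega_{3}(e)-\bar c\,\Omega_{3}(\bre)\big]\,,
\ee
where $\Omega_{3}$ is the Lorentz Chern--Simons form. We have $c=\bar c$ for the bosonic string and $\bar c=0$ for the heterotic string. We keep (b), and assume (a) with $H$ replaced by $\hat H$ and with the known $L_{1}$. Under Green--Schwarz transformations of $B$, the action is invariant under both local Lorentz groups. In the gauge $\bre=e$ it is the usual one.

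The result of \cite{MN} which we need is this. With the four-derivative term in the generalized Bergshoeff--de Roo scheme, a redefinition of order $\alpha'$, quadratic in the torsionful spin connections, turns the action through order $\alpha'$ into an $\ODD$ invariant built from $V$, $\brV$ and $d$. It is enough to know this for $\bre=e$. Indeed, when each connection is built from its own vielbein, both actions are invariant under the same two Green--Schwarz transformations. We adopt this scheme and perform this redefinition first.

An $\ODD$ expression may now contain $V$, $\brV$ and their derivatives, with Lorentz indices contracted within each group. An affine expression is built from $e$, $\bre$ and derivatives of $e,\bre,B,d$, and is covariant under constant $\GL(D)$ and both constant Lorentz groups. These transformations and the shifts of $B$ again bring the vielbeins and $B$ to the background at any point. Hence leading terms and lifts work as before. We write
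\be
V=V(h)\,e^{\lambda}\,,\qquad\brV=\brV(h)\,e^{\bar\lambda}\,,
\ee
where $V(h)$, $\brV(h)$ are obtained from the background vielbeins by exponentiating an off-diagonal $\ODD$ generator. The new fields $\lambda_{mn}$ and $\bar\lambda_{\bar m\brn}$ have two left and two right slots respectively. The proof changes in three places.

First, $\lambda$ and $\bar\lambda$ are two more types of leg. Their test waves are pure gauge, with $h=d=0$ and no condition on momenta or polarizations. They contribute a factor $1$ instead of $p_{i}^{2}$ to (\ref{triangle}). We include them in $W$ and omit none of their variables. They have two slots and give no new relation among the forms (\ref{Q}), so the weight bounds and (\ref{decomp}) are unchanged.

Second, the Noether identities of the Lorentz groups imply the $\lambda$, $\bar\lambda$ equations at order $\nu_{U}$ from the lower equations. We may set $\lambda_{U}=\bar\lambda_{U}=0$ for $|U|\geq2$.

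Third, the action has a quadratic term at order $\alpha'$. Up to a total derivative it is a multiple of $E_{m\brn}E^{m\brn}-E_{0}^{2}$. It is chiral and invariant under linearized gauge transformations, and it does not alter the linear solutions. We include its contribution in the source $F$, order by order in $\alpha'$.

The induction now runs for $k\geq2$ as before. The construction of the corrected symmetry applies to the Lorentz parameters as well as to $X^{A}$. This proves (II).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curvatures}
We return to $\cH$ and $d$ with the undeformed symmetry, and prove (III).

First we show that one dimension with $2D>2N+r$ suffices. The expression $(\delta_{X}-\hcL_{X})T$ has $N+1$ derivatives. At least two of them act on $X$, since a linear $X$ generates an $\ODD$ rotation. At a point where $g=\eta$ and $B=0$, it is thus a chiral polynomial with at most $N+r$ left slots and at most $N+r$ right slots, counting free indices. After polarizing also in the derivatives, each monomial is a pairing of indices with no left-right pair.

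Given one pairing, consider three families: the pairs containing a derivative, those without a right slot, and those without a left slot. Each family has at most $D$ members. We can therefore assign orthonormal basis vectors to the pairs, starting with the first family, so that no vector is repeated within a family. Inserting these vectors kills every other chiral pairing. So the monomials are linearly independent in this dimension, and covariance in it implies covariance in all dimensions.

Now write $T=T'+Z$, where $Z$ is a sum of terms containing the curvatures as in (III), and $T'$ has degree $m\geq1$ and leading term $t$. We shall show that $t$ vanishes on all test waves. By (\ref{ideal}) we can then move its lift to $Z$ and raise the degree of $T'$, until $T'=0$.

On any solution of the two-derivative equations, both $Z$ and $\delta_{X}Z$ vanish, so that
\be
\delta_{X}T'\equiv\hcL_{X}T'\,.
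\label{Ward}
\ee
Insert the solution (\ref{multi}) with $m-1$ independent test waves. At order $\nu_{1}\cdots\nu_{m-1}$ the right side is zero, and the left side is $t$ with one pure gauge leg. Hence $t$ vanishes whenever a leg is pure gauge, and only the waves of type $h$ remain.

Take $m$ such waves, and contract the free indices of $t$ with constant left and right vectors. We label the left ones $\ep_{\alpha}$, $\alpha>m$, and regard them as legs without momentum. Choose
\be
X^{A}=\sqrt2\,V^{A}{}_{n}\,\xi^{n}e^{q\cdot x}\,,
\ee
with $q$ orthogonal to itself, to $\xi$, to all momenta and to all right vectors. (Such parameters resemble the non-Riemannian isometries of \cite{BOP}.) Both $T'$ and the solution (\ref{multi}) are chiral, so every term of (\ref{Ward}) in which $q$ carries a right index vanishes. This removes the inhomogeneous part of $\delta_{X}h$ and all its nonlinear parts. What is left of (\ref{Lie}) maps the wave $j$ to another wave of type $h$:
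\be
p_{j}\to p_{j}+q\,,\qquad\ep_{j}\to\kappa_{j}\ep_{j}+\chi_{j}q-\rho_{j}\xi\,,
\ee
where $\kappa_{j}=\xi\cdot p_{j}$, $\chi_{j}=\xi\cdot\ep_{j}$ and $\rho_{j}=q\cdot\ep_{j}$ are independent variables.

In this section let $a_{ij}=\ep_{i}\cdot p_{j}$ and $b_{ij}=\ep_{i}\cdot\ep_{j}$ refer to left vectors only, and put
\be
\omega_{ij}=\frac{\partial}{\partial a_{ij}}\,,\quad\beta_{ij}=\frac{\partial}{\partial b_{ij}}\,,\quad G_{j}=e^{\sum_{i}\rho_{i}\omega_{ij}}\,,
\ee
with $\omega_{jj}=\omega_{i\alpha}=\kappa_{\alpha}=0$. At order $\nu_{1}\cdots\nu_{m}$, (\ref{Ward}) becomes
\be
\begin{split}
\sum_{j}G_{j}\Big[\kappa_{j}+\sum_{k\neq j}\big\{(\chi_{j}\rho_{k}-\rho_{j}\chi_{k})\beta_{jk}&\\
-\rho_{j}\kappa_{k}\omega_{jk}\big\}\Big]t&=\sum_{j}\kappa_{j}\,t\,.
\end{split}
\label{Killing}
\ee
The terms with $j=\alpha$ come from the rotation of the free indices in $\hcL_{X}T'$.

Suppose $t\neq0$, and expand it in the $s_{ij}$ and in the products of right vectors. Let $f(a,b)\neq0$ be the coefficient of a monomial of the lowest degree in $s$. It obeys (\ref{Killing}), in which those variables are inert. The coefficients of $\kappa_{k}\rho_{i}\rho_{j}$, $\kappa_{k}\rho_{k}\rho_{j}$ and $\chi_{k}\rho_{i}\rho_{j}$, for distinct $i,j,k$, give three relations on $f$:
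\begin{gather}
\omega_{ik}\omega_{jk}=\omega_{ij}\omega_{jk}+\omega_{ji}\omega_{ik}\,,\label{R1}\\
\omega_{jk}\omega_{kj}=0\,,\label{R2}\\
(\omega_{ik}-\omega_{ij})\beta_{jk}+(\omega_{jk}-\omega_{ji})\beta_{ik}=0\,.\label{R3}
\end{gather}
Moreover $t$ vanishes for $\ep_{i}=p_{i}$. At the lowest degree in $s$, this says
\be
\textstyle\sum_{k}a_{ki}\beta_{ik}f=0\qquad\text{for }i\leq m\,.
\label{R4}
\ee

As in the theory of natural operators~\cite{Markl}, we draw a monomial as a graph, with an arrow $i\to j$ for $a_{ij}$ and a line for $b_{ij}$. Each vertex has either one outgoing arrow or one line. The coefficient of a graph in $f$ is obtained by applying the corresponding product of the $\omega$'s and $\beta$'s. We show in three steps that every coefficient vanishes.

\emph{Cycles.} By (\ref{R1}), $\omega_{ij}\omega_{jk}=\omega_{ik}(\omega_{jk}-\omega_{ji})$, which replaces a cycle by shorter ones. A cycle of length two gives zero by (\ref{R2}).

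\emph{Branchings.} In a graph without cycles, all arrows lead towards the lines. Relation (\ref{R1}) replaces two arrows with a common head by chains. This increases the total distance of the vertices from the lines, which is bounded. It is therefore enough to consider disjoint unions of paths, each with one line and with its arrows pointing towards that line. No arrow ends on a vertex $\alpha$, so these occur only at the ends of paths.

\emph{Paths.} For an interior vertex $i$ with neighbors $j,k$, (\ref{R4}) states that the graphs containing $a_{ji}b_{ik}$ and $b_{ji}a_{ki}$ have opposite coefficients. So the line can be moved to either end of its path. If that end is a vertex $i\leq m$, the coefficient vanishes, again by (\ref{R4}). As $m\geq1$, the only graphs left contain a path
\be
\alpha\;\text{---}\;i_{1}\leftarrow\cdots\leftarrow i_{n}\leftarrow\alpha'\,,\qquad n\geq1\,.
\ee
For $i=\alpha'$, (\ref{R1}) reads $\omega_{\alpha'k}\omega_{jk}=\omega_{\alpha'j}\omega_{jk}$, so the head of the last arrow can be moved from $i_{n}$ to $i_{1}$. But (\ref{R3}) with $(i,j,k)=(\alpha',i_{1},\alpha)$ gives $\omega_{\alpha'i_{1}}\beta_{i_{1}\alpha}=0$.

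Thus $f=0$, a contradiction, and (III) follows.

The same conclusion applies to actions. If $\int e^{-2d}\cL_{k}$ is invariant under (\ref{Lie}), its variational derivative with respect to $d$ is $e^{-2d}T$, with $T$ a covariant scalar. Since $\cL_{k}$ contains $d$ only through its derivatives,
\be
\int e^{-2d}\cL_{k}=-\tfrac12\int e^{-2d}\,T\,.
\ee
By (III) this is proportional to the two-derivative field equations, and it contributes to no amplitude at order $\alpha'^{k}$. The $\zeta(3)\alpha'^{3}$ term does contribute, so the deformation in (I) is unavoidable. For $N=8$, the bound in (III) includes $D=10$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}
Under the standard assumptions (a) and (b), the $\ODD$ rewriting of \cite{JLP} extends to the full tree-level action. A single redefinition in $D$ dimensions then makes the duality manifest in every toroidal reduction. The undeformed covariant tensors cannot play the role proposed for them, since by (III) they all vanish on Ricci-flat backgrounds with constant dilaton and vanishing $H$.

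Our proof also explains why the order $\alpha'$ is special. The homology which obstructs (\ref{decomp}) has weight at most four. In the case $n=1$, its top class is the product $\theta\psi\bar\psi$ on an $h$ leg. This corresponds to a term $H^{\lambda\mu\nu}\partial_{\lambda}\varphi\,\partial_{\mu}\varphi\,\partial_{\nu}\varphi$, which has the form of the Green--Schwarz type coupling found in \cite{EHS}. Its presence is consistent with \cite{HohmBI}, and its absence at higher weight accounts for the generalized metric formulation found in \cite{HMP}.

There is no conflict with \cite{HW}, where the double-gauge transformations are kept undeformed. On the other hand, (I) at order $\alpha'^{3}$ disagrees with the conclusion of \cite{HKW}, as does the explicit construction of \cite{HMP}. We have not traced the origin of this disagreement.

Each step of our construction is a finite problem in linear algebra, but we have not computed any $\cL_{k}$, nor do we claim that the series converges. Off-shell closure of the $\ODD$ covariant gauge transformations, which holds at order $\zeta(3)\alpha'^{3}$~\cite{HMP}, remains to be shown in general. The inclusion of Ramond--Ramond fields is also of interest.

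\end{document}
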